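\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm, array}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\newcommand{\gt}{\mathfrak}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}

\begin{document}
\title[Multiplicity one for Harish-Chandra modules]{Multiplicity one and automatic continuity \\
for Harish-Chandra modules \\ via commuting varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

All representations are complex. Let $G$ be a real reductive group and $G'\subset G$ a reductive
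subgroup stable under a Cartan involution. This involution splits the complexified Lie algebra as
$\gt g=\gt g_0\oplus\gt g_1$. Let $K$ be the complexification of the corresponding maximal compact
subgroup. Primes mark the same objects for $G'$. A {\it Harish-Chandra module} is a
$(\gt g,K)$-module $\pi$ of finite length, and $\pi^\infty$ stands for its Casselman--Wallach
globalisation. Restricting continuous operators to $K$-finite vectors gives an injection
$$
(\ast)\qquad \Hom_{G'}(\pi^\infty,\pi'^{\,\infty})\hookrightarrow\Hom_{\gt g',K'}(\pi,\pi').
$$
We study $(\ast)$ when $G$ is one of the groups
$$
\GL_{n+1}(\CC),\ \ \GL_{n+1}(\RR),\ \ \Un(p{+}1,q),\ \ \Or_{n+1}(\CC),\ \ \Or(p{+}1,q),\ \
\SO_{n+1}(\CC),\ \ \SO(p{+}1,q),
$$
and $G'$ is the subgroup of the same type with $n$ in place of $n+1$, or $p$ in place of $p+1$.

There are two problems. The first is whether the right-hand side of $(\ast)$ has dimension at most
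one for irreducible $\pi$ and $\pi'$. This algebraic form of multiplicity one is the form that
matters in rationality questions, cf.~\cite{ja}. The second is whether $(\ast)$ is bijective.
Such {\it automatic continuity} was conjectured by Kobayashi \cite{ko} for all pairs with
$(G{\times}G')/G'$ real spherical. The earlier results known to us are the following:
\begin{itemize}
\item[$\bullet$] for irreducible $\pi,\pi'$, the {\it left}-hand side of $(\ast)$ has dimension at
most one, by Sun and Zhu \cite{sz} and, for general linear groups, Aizenbud and Gourevitch
\cite{ag}; the proofs use distributions on $G$ and need continuity;
\item[$\bullet$] $(\ast)$ is bijective for spherical principal series of orthogonal and unitary
groups of rank one, by Frahm and \O rsted \cite{fo};
\item[$\bullet$] algebraic multiplicity one holds for trilinear forms on $\GL_2(\RR)$ and
$\GL_2(\CC)$, which are orthogonal cases in dimension four up to centre and isogeny, see \cite{lo};
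\item[$\bullet$] invariant functionals for a symmetric subgroup are automatically continuous,
by van den Ban and Delorme \cite{bd}; in general $G'$ is not symmetric in $G{\times}G'$.
\end{itemize}
We solve both problems for all seven families. In sections~1--3, we prove that
$\dim\Hom_{\gt g',K'}(\pi,\pi')\le 1$ for all irreducible $\pi$ and $\pi'$ (Theorem~\ref{one}).
The proof is algebraic and does not use the theorem of \cite{sz}, which follows from it. In
section~4, we prove that $(\ast)$ is bijective for all Harish-Chandra modules
(Theorem~\ref{cont}). The other pairs in Kobayashi's conjecture are not considered.

The method comes from Yakimova's paper \cite{y} on commuting varieties of involutions, which
continues the work of Richardson \cite{r} and Panyushev \cite{pa}. There a commuting variety is
fibred over one of its two entries, the fibres vary continuously along sheets, and pairs involving
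nilpotent elements are shown to be limits of generic pairs. We apply this plan to a variety of
almost commuting pairs in $K\times\gt g_1$. As in \cite{y}, it is irreducible for some
involutions and reducible for others. In either case its generic points can be described, and this
is enough to run the Gelfand--Kazhdan argument inside the Hecke algebra of $(\gt g,K)$.
Moment maps have recently been used for a related purpose by Li, Xiao and Yu \cite{lxy}, in
their proof of the Gelfand property for complex symmetric pairs; see also \cite{ge}.

\section{Almost commuting variety}

Let $V=\CC^{n+1}$ with $n\ge0$, let $e$ be the last basis vector, and let $V'$ be the span of the
others. The {\it corner} of a matrix is its upper left $n{\times}n$ block. Orthogonal groups are
defined by $g^tg=1$. If $G$ has a signature, then $n=p+q$ and $V=V_a\oplus V_b$ is a sum of coordinate
subspaces with $e\in V_a$ and $\dim V_b=q$. Let $J$ act as $1$ on $V_a$ and as $-1$ on $V_b$.
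A matrix is {\it odd} if it anticommutes with $J$. We realise $\Or(p{+}1,q)$ as
$\Or(V)\cap\Un(p{+}1,q)$. Identify $\gt g_0$ and $\gt g_1$ with the complex spans of the
skew-Hermitian and of the Hermitian matrices in ${\rm Lie}\,G$. This gives the following list.
$$
\begin{array}{c|l|l|l}
 & G & K & \gt g_1\\ \hline
(1) & \GL_{n+1}(\CC) & \GL(V) & \text{all matrices}\\
(2) & \GL_{n+1}(\RR) & \Or(V) & \text{symmetric matrices}\\
(3) & \Un(p{+}1,q) & \GL(V_a)\times\GL(V_b) & \text{odd matrices}\\
(4) & \Or_{n+1}(\CC) & \Or(V) & \text{skew-symmetric matrices}\\
(5) & \Or(p{+}1,q) & \Or(V_a)\times\Or(V_b) & \text{odd skew-symmetric matrices}
\end{array}
$$
Cases $(4')$ and $(5')$ are obtained from (4) and (5) by imposing $\det=1$ on $G$ and $K$.
In all cases $K'=K\cap\GL(V')$ and $\gt g_i'=\gt g_i\cap\gt{gl}(V')$. The trace form is
non-degenerate on each $\gt g_i$ and $\gt g_i'$, and the corner of an element of $\gt g_i$ lies in
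$\gt g'_i$.

Define the {\it almost commuting variety} $\gt C\subset K\times\gt g_1$ as the subscheme with
equations
$$
\tr\bigl(y(kxk^{-1}-x)\bigr)=0,\qquad y\in\gt g_1'.
$$
They say that $kxk^{-1}-x$ has zero corner. Every irreducible component of $\gt C$ has dimension at least
$$
d:=\dim K+\dim\gt g_1-\dim\gt g_1'.
$$

In cases (1)--(5), put $\gamma=1$. In cases $(4')$ and $(5')$, let $\gamma$ be a diagonal matrix with
entries $\pm1$ such that $\gamma e=e$ and $\det\gamma=(-1)^{\lfloor (n+1)/2\rfloor}$. Then
$\tau(g)=\gamma g^t\gamma$ is an anti-involution of $G$ preserving $G'$ and the Cartan
decomposition. Let $\tau$ act on $K\times\gt g_1$ by
$$
\tau(k,x)=\bigl(\gamma k^t\gamma,\ \gamma(kxk^{-1})^t\gamma\bigr).
$$
In the coordinates $k$ and $z=kx$, this is the map
$(k,z)\mapsto(\gamma k^t\gamma,\gamma z^t\gamma)$. Since $kxk^{-1}-x=[z,k^{-1}]$, the scheme $\gt C$
is $\tau$-stable. It is also stable under conjugation by $K'$.

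Let $R$ be the {\it Hecke algebra} of $(\gt g,K)$, that is, the convolution algebra of $K$-finite
distributions on $G$ supported on the maximal compact subgroup. The $(\gt g,K)$-modules are the
same as the approximately unital $R$-modules, see \cite[Ch.~I]{kv}. Call a linear functional on $R$
{\it invariant} if it vanishes on $[\gt g',R]$ and is fixed by $K'$-conjugation.

\begin{lm}\label{hecke}
If $\tau$ acts trivially on $\CC[\gt C]^{K'}$, then every invariant functional on $R$ is fixed
by~$\tau$.
\end{lm}
\begin{proof}
The Cartan decomposition $g=k\exp x$ identifies $R$ with $\CC[K]\otimes S(\gt g_1)$. Filter $R$ by
the order of transversal derivatives. Using the trace form, we get $\gr R=\CC[K\times\gt g_1]$.
The identity $(k\exp x)^t=k^t\exp\bigl((kxk^{-1})^t\bigr)$ shows that $\tau$ acts on $\gr R$ by
the formula above. For $y\in\gt g_1$, right convolution with $y$ multiplies symbols by
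$\tr(yx)$, and left convolution multiplies them by $\tr(ykxk^{-1})$. Hence
$\gr(R/[\gt g',R])$ is a quotient of $\CC[\gt C]$.

All these spaces are rational modules over the reductive group $K'\rtimes\langle\tau\rangle$.
Consider its character that is trivial on $K'$ and equals $-1$ at $\tau$. It does not occur in
$\CC[\gt C]$, so it does not occur in $R/[\gt g',R]$. Thus $\Theta-\Theta\circ\tau=0$ for every
invariant functional $\Theta$.
\end{proof}

\section{Semisimple elements and cyclic pairs}

In this section, whatever is said about (4) and (5) also applies to $(4')$ and $(5')$.

The fibre of $\gt C$ over $k\in K$ is the kernel of a linear map $\gt g_1\to\gt g_1'$ whose adjoint is
$y\mapsto k^{-1}yk-y$. So the dimension of this fibre is
\begin{equation}\label{fibre}
\dim\gt g_1-\dim\gt g_1'+\dim(\gt g_1')_k,
\end{equation}
where subscripts denote centralisers. This leads to the commuting variety
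$$
\gt D=\{(k,y)\in K\times\gt g_1'\mid ky=yk\}.
$$
In cases (2) and (5), call $y\in\gt g_1'$ {\it special} if it is semisimple and its non-zero
eigenvalues are simple. In cases (1), (3) and (4), only $y=0$ is called special.

\begin{lm}\label{dim}
Let $\gt E\subset\gt D$ be irreducible and locally closed. Then $\dim\gt E\le\dim K$.
If equality holds, then there is a special $y$ such that $\{k\mid (k,y)\in\gt E\}$ contains a
non-empty open subset of $K_y$.
\end{lm}
\begin{proof}
Write $\gt g_0=\gt g_0'\oplus\gt g_0''$, where $\gt g_0''$ consists of the matrices with zero corner.
For $y\in\gt g'_1$ we have
$$
\left[\begin{pmatrix}0&v\\ u&c\end{pmatrix},\begin{pmatrix}y&0\\0&0\end{pmatrix}\right]
=\begin{pmatrix}0&-yv\\ uy&0\end{pmatrix}.
$$
In (1), $u$ and $v$ are arbitrary. In (3), they are arbitrary with support in $V_a$. In (2) and (4),
$u=-v^t$. In (5), $u=-v^t$ and $v\in V_a$. It follows that
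$\dim Ky-\dim K'y=\alpha\rk y$, where $\alpha$ is given in the table.
$$
\begin{array}{c|ccccc}
 &(1)&(2)&(3)&(4)&(5)\\ \hline
\alpha&2&1&1&1&1/2\\
\beta&1&1&1/2&1/2&1/2
\end{array}
$$

Let $Y\subset\gt g'_1$ be the set of elements with $\dim K'y=m$, of rank $s$, and with exactly $j$
distinct non-zero eigenvalues. Finitely many such sets cover $\gt g_1'$. The characteristic
polynomials of the elements of $Y$ depend on at most $\beta j$ parameters, because the spectrum
is symmetric about $0$ in (3)--(5). By \cite{kr}, the elements of $\gt g'_1$ with a given
characteristic polynomial form finitely many $K'$-orbits. Hence $\dim Y\le m+\beta j$.
The fibre of $\gt D$ over $y\in Y$ is $K_y$, of dimension $\dim K-m-\alpha s$. So the part of $\gt D$
over $Y$ has dimension at most
$$
\dim K+\beta j-\alpha s\le\dim K,
$$
since $j\le s$ and $\beta\le\alpha$.

A dense part of $\gt E$ lies over a single $Y$. If $\dim\gt E=\dim K$, then $\beta j=\alpha s$, and
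the fibre of $\gt E$ over some $y\in Y$ has dimension $\dim K_y$. Thus either $s=0$, or
$\alpha=\beta$ and $j=s$. In both cases $y$ is special.
\end{proof}

Call a pair $(k,x)$ {\it cyclic} if $e$ generates $V$ under $k,x$ and also under $k^t,x^t$.
Equivalently, neither of these two pairs of matrices has a non-zero invariant subspace in $V'$.
This is an open condition.

\begin{lm}\label{cyc}
Let $y$ be special. For all $k$ in a dense open subset of $K_y$, there is $x\in\gt g_1$ such that
$(k,x)$ is a cyclic point of $\gt C$.
\end{lm}
\begin{proof}
Define a decomposition $V=V_1\oplus V_2$ with $e\in V_1$ and $V_2\subset V'$ as follows.
In (1), (2) and (4), put $V_1=\ker y$ and $V_2={\rm im}\,y$. In (3) and (5), put $V_1=\ker y\cap V_a$
and $V_2={\rm im}\,y\oplus(\ker y\cap V_b)$. Then $K_y$ is a union of components of $K_1\times K_2$,
where $K_1$ is $\GL(V_1)$ or $\Or(V_1)$. In (1) and (4) we have $V_2=0$. In (2), (3) and (5), the group
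$K_2$ is
$$
\{\pm1\}^{\rk y},\qquad \GL(V_b),\qquad \{\pm1\}^{\rk y/2}\times\Or(\ker y\cap V_b),
$$
respectively. Each component of an orthogonal group contains elements with simple spectrum. Such an
element has a cyclic vector of norm $1$, and all vectors of norm $1$ are conjugate. Hence a generic
$k$ in any component of $K_y$ has two properties:
\begin{itemize}
\item[\sf (i)] under $k$, the vector $e$ generates $V_1$ and the covector $e^t$ generates $V_1^*$;
\item[\sf (ii)] $V_2$ is a sum of one-dimensional joint eigenspaces of $k$ and $y$.
\end{itemize}
In (1) and (4), we can now take $x=0$.

In the other cases, choose a basis of $V_2$ consisting of joint eigenvectors. Let $u$ be one of them,
with $ku=cu$. The map $k-c\colon V_1\to V_1/\CC e$ has a non-zero kernel; let $b(u)$ be a non-zero
vector in it. This defines $b\colon V_2\to V_1$, which we extend by zero on $V_1$. The image of
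$kbk^{-1}-b$ lies in $\CC e$, so this matrix has zero corner. In (3), $b$ is odd. In (5), $J$
interchanges the eigenlines of $y$ with opposite non-zero eigenvalues, and $k$ acts on both by the
same scalar. Hence we can arrange that $b(Ju)=-b(u)$ for all $u$, and then $b$ is odd. Put
$$
x=y+b+b^t\ \text{ in (2)},\qquad x=b+b_1^t\ \text{ in (3)},\qquad x=y+b-b^t\ \text{ in (5)},
$$
where $b_1$ is built from $(k^t)^{-1}$ in the same way as $b$ from $k$. Then $(k,x)\in\gt C$.

Let $E\subset V'$ be stable under $k$ and $x$. By {\sf (i)}, $E\subset V_2$. On $V_2$ we have $x=y+b$,
so $b(E)=0$ and $E$ is $y$-stable. If $E\ne0$, then by {\sf (ii)} it contains one of the basis vectors
$u$, contradicting $b(u)\ne0$. In (2) and (5), the pair $k^t,x^t$ has the same invariant subspaces as
$k,x$. In (3), we repeat the argument for $k^t,x^t$ using $b_1$.
\end{proof}

\begin{thm}\label{geom}
The scheme $\gt C$ is a reduced complete intersection in $K\times\gt g_1$, and cyclic pairs are
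dense in it. In cases $(1)$, $(3)$ and $(4')$, it is irreducible.
\end{thm}
\begin{proof}
Let $\gt Z$ be an irreducible component of $\gt C$. In the closure of its image in $K$, take the dense
open subset $U$ where $\dim(\gt g'_1)_k$ is minimal. Over $U$, the underlying varieties of $\gt C$ and
$\gt D$ are vector bundles $\gt C_U$ and $\gt D_U$, and $\gt Z$ is the closure of $\gt C_U$.
By \eqref{fibre} and Lemma~\ref{dim},
$$
0\le\dim\gt Z-d=\dim\gt D_U-\dim K\le0.
$$
So $\dim\gt Z=d$, and $\gt C$ is a complete intersection. Moreover, $U$ contains a non-empty open subset
of $K_y$ for some special $y$. By Lemma~\ref{cyc}, $\gt Z$ contains a cyclic pair. In (1), (3) and
$(4')$, we have $y=0$ and $K$ is connected, so there is only one possibility for $U$ and for $\gt Z$.

A generically reduced complete intersection is reduced. It remains to check that the defining equations
have independent differentials at a cyclic point $(k,x)$. Suppose that the equation given by
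$y\in\gt g'_1$ has zero differential there. Varying $x$, we see that $y$ commutes with $k$. Varying $k$,
we then see that $[x,y]\in\gt g_0$ is orthogonal to $\gt g_0$, so $[x,y]=0$. Since $ye=0$ and $e$
generates $V$, we get $y=0$.
\end{proof}

\begin{ex}
In case (2), $d=\dim\gt g_1$. Hence the linear space $\{1\}\times\gt g_1$ is a component of $\gt C$.
For $n\ge1$ it does not dominate a component of $K$, so non-zero special elements are really needed.
\end{ex}

\section{Multiplicity one holds for Harish-Chandra modules}

Recall that $z=kx$.

\begin{lm}\label{words}
For every $(k,x)\in\gt C$ and every non-commutative polynomial $w$,
$$
e^t\,w(k,z)\,e=e^t\,w(k^t,z^t)\,e.
$$
\end{lm}
\begin{proof}
The variety of case (1) contains all the others, so we treat only this case. It is irreducible by
Theorem~\ref{geom}. We may therefore assume that $e$ is a cyclic vector for $k$ and for $k^t$.
Define $h\in\GL(V)$ by $hk^je=(k^t)^je$ for all $j$. The non-degenerate form
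$\langle v_1,v_2\rangle=v_1^thv_2$ satisfies $\langle k^ie,k^je\rangle=e^tk^{i+j}e$. So it is symmetric,
$k$ is self-adjoint, and $V'=e^\perp$.

Since $(\gt g'_1)_k=0$, formula \eqref{fibre} shows that the matrices $z$ for which $[z,k^{-1}]$ has zero
corner form a space of dimension $2n+1$. If $z$ is self-adjoint, then this corner is skew-adjoint.
Hence the self-adjoint solutions already form a space of dimension at least
$\binom{n+2}2-\binom n2=2n+1$. Thus every solution is self-adjoint, that is, $hzh^{-1}=z^t$. We also have
$hkh^{-1}=k^t$, $he=e$ and $e^th=e^t$. The identity follows.
\end{proof}

\begin{lm}\label{orbit}
If $(k,x)\in\gt C$ is cyclic, then $\tau(k,x)$ is $K'$-conjugate to $(k,x)$.
\end{lm}
\begin{proof}
By cyclicity, $w(k,z)e=0$ if and only if $e^tw_1(k,z)w(k,z)e=0$ for all $w_1$. The same holds for
$k^t,z^t$. So, by Lemma~\ref{words}, the rule $w(k,z)e\mapsto w(k^t,z^t)e$ defines an element
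$h\in\GL(V)$ with $e^th=e^t$. It is the unique matrix such that
\begin{equation}\label{h}
he=e,\qquad hk=k^th,\qquad hz=z^th.
\end{equation}
In particular, $h\in\GL(V')$. The matrix $h^t$ also satisfies \eqref{h}, so $h^t=h$. If $G$ has a
signature, then $JhJ$ satisfies \eqref{h}, so $h$ commutes with $J$. If $K\subset\Or(V)$, then
$k^t=k^{-1}$ and $z^t=\pm k^{-1}zk^{-1}$. In that case $h^2$ commutes with $k$ and $z$ and fixes $e$.
Hence $h^2=1$ and $h\in\Or(V')$. This proves that $h\in K'$ in cases (1)--(5).

In $(4')$ and $(5')$, we must show that $\det(\gamma h)=1$. The variety of case $(4')$ is irreducible and
contains that of $(5')$. On its cyclic locus, $\det h$ is a regular function with values $\pm1$, hence
constant. Evaluate it at $(k,0)$ with $k\in\SO(V)$ generic. The involution $h$ interchanges
$\lfloor(n+1)/2\rfloor$ pairs of eigenlines of $k$. If $n+1$ is odd, it also fixes the non-zero component of
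$e$ in the remaining eigenline. So $\det h=\det\gamma$.
\end{proof}

The next statement is an algebraic counterpart of the theorems on invariant distributions in
\cite{agrs} and \cite{sz}.

\begin{thm}\label{sym}
Every invariant functional on $R$ is fixed by $\tau$.
\end{thm}
\begin{proof}
Let $f\in\CC[\gt C]^{K'}$. By Lemma~\ref{orbit}, $f-\tau f$ vanishes at all cyclic points. By
Theorem~\ref{geom}, it is zero. Now apply Lemma~\ref{hecke}.
\end{proof}

\begin{thm}\label{one}
Let $(G,G')$ belong to one of the seven families. If $\pi$ is an irreducible $(\gt g,K)$-module and $\pi'$
is an irreducible $(\gt g',K')$-module, then $\dim\Hom_{\gt g',K'}(\pi,\pi')\le1$.
\end{thm}
\begin{proof}
(1) Irreducible modules are admissible, so the character $r\mapsto\tr\pi(r)$ is defined on $R$, and it
determines $\pi$. By Theorem~\ref{sym}, it is fixed by $\tau$. Hence $\pi$ is isomorphic to its $K$-finite
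dual with $R$ acting through $\tau$. In other words, $\pi$ carries a non-degenerate bilinear form $B$ with
$B(rv,w)=B(v,\tau(r)w)$. By Schur's lemma, $B(v,w)=\varepsilon B(w,v)$ with $\varepsilon=\pm1$.

If $n\ge1$, then $G'$ is itself in our list, after permuting the basis and possibly interchanging $V_a$ and
$V_b$. Its own anti-involution differs from $\tau|_{G'}$ by a conjugation from $K'$. Indeed, in $(4')$ and
$(5')$, the two matrices $\gamma$ have equal determinants if $n$ is even; if $n$ is odd, one of them may
be replaced by its negative. So $\pi'$ carries a form $B'$ with the same property with respect to
$\tau|_{G'}$. For $n=0$ this is obvious.

(2) Identify $v\otimes w$ with the operator $u\mapsto B(w,u)v$. By the density theorem, $R$ maps onto
$\pi\otimes\pi$. Here $\tau$ becomes $v\otimes w\mapsto\varepsilon\,w\otimes v$, and the commutator with
$y\in\gt g$ becomes $v\otimes w\mapsto yv\otimes w-v\otimes\tau(y)w$. Let
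$\varphi_1,\varphi_2\colon\pi\to\pi'$ be $(\gt g',K')$-maps with $\varphi_1\ne0$. Then
$v\otimes w\mapsto B'(\varphi_1v,\varphi_2w)$ defines an invariant functional on $R$. Theorem~\ref{sym} gives
$$
B'(\varphi_1v,\varphi_2w)=\varepsilon B'(\varphi_1w,\varphi_2v).
$$
Since $\varphi_1$ is surjective, $\varphi_1v=0$ implies $\varphi_2v=0$. Thus $\varphi_2$ factors through
$\varphi_1$, and by Schur's lemma it is a multiple of $\varphi_1$.
\end{proof}

\section{Automatic continuity}

Here we again pass to a limit from generic semisimple parameters, now in the principal series.
We use the Casselman--Wallach theorem, see \cite{bk}: the functor $\pi\mapsto\pi^\infty$ is exact, and it
is an equivalence onto the category of admissible smooth Fr\'echet representations of moderate growth and
finite length. Until the proof of Theorem~\ref{cont}, we are in one of the cases (1)--(5).

Let $\bG=G\times G'$ and let $H\cong G'$ be the diagonal subgroup. Let $\bK\subset\bG$ be the maximal
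compact subgroup and $L=\bK\cap H$. Let $\gt p$ and $\gt p_H$ be the Hermitian parts of the real Lie algebras
of $\bG$ and $H$, and let $\gt q$ be the orthogonal complement of $\gt p_H$ in $\gt p$. Thus $\gt q$ consists of
the pairs $(x,-x')$, where $x\in\gt g_1$ is Hermitian and $x'$ is its corner.

\begin{lm}\label{open}
{\sf (i)} The restriction map $\CC[\gt p]^{\bK}\to\CC[\gt q]^L$ is an isomorphism.

{\sf (ii)} There is a minimal parabolic subgroup $P=MAN$ of $\bG$, with $M=Z_{\bK}(A)$, such that $HP$
is open and $S:=H\cap P$ is a subgroup of $M$. Moreover, $S$ is a principal isotropy group for $L$ acting
on $\gt q$.
\end{lm}
\begin{proof}
Write $x=\left(\begin{smallmatrix}x'&v\\u&c\end{smallmatrix}\right)$. By the first fundamental theorem for
general linear and orthogonal groups, $\CC[\gt q]^L$ is generated by $c$, $\tr x'^j$ and $ux'^jv$.
(In (3) and (5), a positive even power of $x'$ has equal traces on $V_a\cap V'$ and on $V_b$.) The identity
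$$
\det(t-x)=\det(t-x')\bigl(t-c-u(t-x')^{-1}v\bigr)
$$
expresses these generators polynomially through the coefficients of the two characteristic polynomials.
So the restriction map is surjective.

The map $\bK\times\gt q\to\gt p$ is a submersion at $(1,\xi)$ if and only if
\begin{equation}\label{trans}
\text{no non-zero element of $\gt p_H$ commutes with $\xi$.}
\end{equation}
Take $x$ whose non-zero entries correspond to the edges of a path on the basis vectors starting at $e$.
In (1), (2) and (4), let the path visit all basis vectors. In (3) and (5), let it alternate between $V_a$ and
$V_b$ until one of them is exhausted. A Hermitian $y\in\gt g_1'$ commuting with $x$ kills $e$, hence all
vectors of the path, hence is zero. So \eqref{trans} holds for generic $\xi\in\gt q$, and $\bK\gt q$ has
interior points in $\gt p$. This proves {\sf (i)}.

Choose $\xi\in\gt q$ satisfying \eqref{trans} and lying on a principal orbit both for $L$ in $\gt q$ and for
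$\bK$ in $\gt p$. Let $P$ be the minimal parabolic subgroup defined by $\xi$. Then $M=\bK_\xi$ and
$\bG/P\cong\bK\xi$. Invariants separate the orbits of a compact group, so {\sf (i)} gives
$\bK\xi\cap\gt q=L\xi$. This intersection is transversal, whence
$$
\dim\bG/P=\dim L\xi+\dim\gt p_H=\dim H/L_\xi.
$$
It remains to show that $H\cap P=L_\xi$. For $y\in\gt p$, put $F(t)=(y,\exp(ty)\cdot\xi)$, where the dot is
the action of $\bG$ on $\bK\xi$. Then $F'(0)=\sum_{\alpha>0}\alpha(\xi)|y_\alpha|^2$, where $y_\alpha$ is
the component of $y$ in the sum of the restricted root spaces for $\pm\alpha$. The same computation at other
points of $\bK\xi$ shows that $F$ is non-decreasing. Now let $l\exp y\in P$ with $l\in L$ and $y\in\gt p_H$.
Then $\exp(y)\cdot\xi=l^{-1}\xi\in\gt q$, so $F(0)=F(1)=0$. Therefore $[y,\xi]=0$. By \eqref{trans}, $y=0$,
and $l\in L_\xi$.
\end{proof}

Let $\gt a^*$ be the complexified dual of ${\rm Lie}\,A$, let $\nu=\dim A$, and let $W=N_{\bK}(A)/M$. For an
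irreducible representation $\sigma$ of $M$ and $\lambda\in\gt a^*$, let $I(\sigma,\lambda)$ be the
Harish-Chandra module of the normalised principal series of $\bG$. The following construction is not new, see
\cite{fr}. We prove it in the form we need.

\begin{lm}\label{fam}
There are $\dim\sigma^S$ families of continuous $H$-invariant functionals on $I(\sigma,\lambda)^\infty$ that
are meromorphic in $\lambda\in\gt a^*$ and linearly independent away from their poles.
\end{lm}
\begin{proof}
Such a functional is a $\sigma^*$-valued generalised function $u$ on $X=H\backslash\bG\cong G$ satisfying
$u(xman)=a^{\lambda-\rho}\sigma^*(m)^{-1}u(x)$. For $\eta\in(\sigma^*)^S$, define $u_\lambda$ on the open
orbit $\Omega\cong(S\backslash M)AN$ by $u_\lambda(Hman)=a^{\lambda-\rho}\sigma^*(m)^{-1}\eta$, and extend
it by zero.

Since $X$ is affine and $N$ is unipotent, the $N$-invariant polynomials on $X$ separate generic $N$-orbits.
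By homogeneity, they separate all $N$-orbits in $\Omega$. They form an $M$-stable algebra that is spanned by
$A$-weight vectors and closed under complex conjugation. By the Stone--Weierstrass theorem, their restrictions
give all $M$-finite functions on $S\backslash M$. The weights of those that are non-zero on $\Omega$ span
$\gt a^*$. Averaging squared absolute values over $M$, we find polynomials $f_1,\dots,f_\nu\ge0$ with
$f_i(Hman)=a^{\mu_i}$, where the $\mu_i$ form a basis of $\gt a^*$.

So each coordinate of $u_\lambda$ is a finite sum of terms
$1_\Omega\,f\,f_1^{s_1}\cdots f_\nu^{s_\nu}$. Here $f$ is a polynomial and, up to additive constants, the $s_i$
are the coordinates of $\lambda$ in this basis. These terms are locally bounded when all ${\rm Re}\,s_i\ge0$.
As $\Omega$ is semi-algebraic, they continue meromorphically as distributions, by \cite{at}, \cite{bg}.
Equivariance is preserved by continuation. Linear independence is seen by restricting to $\Omega$.
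\end{proof}

Since $\bG/P$ is compact, near any $\lambda_0$ we can make these families holomorphic by multiplying them by a
non-zero holomorphic function.

The Hecke algebra of $\bG$ is $R\otimes R'$. The map $(g,g')\mapsto gg'^{-1}$ identifies its coinvariants under the
right action of $(\gt h,L)$ with $R$. Thus $R$ is a $(\gt g\oplus\gt g',\bK)$-module. For each Harish-Chandra
module $E$ of $\bG$, with contragredient $E^\vee$, there is a natural bijection between morphisms
$T\colon R\to E$ and $(\gt h,L)$-invariant functionals on $E^\vee$, cf.~\cite[Ch.~II]{kv}. Call $T$
{\it continuous} if its functional extends continuously to $(E^\vee)^\infty$.

The algebra $\CC[\gt p]^{\bK}$ is freely generated by $\nu$ traces of powers. These extend to $\bG$-invariant
polynomials on ${\rm Lie}\,\bG$. Their symmetrisations generate a polynomial algebra $Z$ of $\bG$-invariant
elements in the enveloping algebra. It acts on $I(\sigma,\lambda)^\vee$ through a polynomial map
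$c_\sigma\colon\gt a^*\to{\rm Spec}\,Z$. Up to signs, the leading terms of $c_\sigma$ are the basic
$W$-invariants. Hence $c_\sigma$ is finite of degree $|W|$. For a $\bK$-type $\delta$ and a module $E$, write
$E_\delta=\Hom_{\bK}(\delta,E)$.

\begin{lm}\label{ar}
Let $\gt m\subset Z$ be a maximal ideal, let $j\ge1$, and let $\delta$ be a $\bK$-type. There is a continuous
morphism $R\to E$ whose kernel on $R_\delta$ is contained in $\gt m^jR_\delta$.
\end{lm}
\begin{proof}
(1) For the filtration of Lemma~\ref{hecke}, we have $\gr R_\delta=(\delta^*\otimes\CC[\gt q])^L$. By
Lemma~\ref{open}, $\gr Z$ acts on it as $\CC[\gt q]^L$. This module of covariants is finitely generated and
torsion-free. Its rank is $\dim\delta^S$, the dimension of its space of values at a principal point. So
$R_\delta$ is a finitely generated torsion-free $Z$-module of rank $\dim\delta^S$.

(2) Let $\sigma$ run through the finitely many representations with $[\delta^*:\sigma]\ne0$. This number is the
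multiplicity of $\delta$ in $I(\sigma,\lambda)^\vee$. Lemma~\ref{fam} gives morphisms
$T_{\sigma,\eta,\lambda}\colon R\to I(\sigma,\lambda)^\vee$, where $\eta$ runs through a basis of $(\sigma^*)^S$.
Recall that, for $\lambda$ outside a countable union of hyperplanes, $I(\sigma,\lambda)$ is irreducible and is
isomorphic only to principal series with $W$-conjugate parameters (see \cite{sv}; Clifford theory handles the
disconnected orthogonal groups).

Take $c\in{\rm Spec}\,Z$ outside a suitable set of measure zero. For each $\sigma$ there are exactly $|W|$ points
$\lambda$ with $c_\sigma(\lambda)=c$. The corresponding modules are irreducible, and each isomorphism class comes
from at most $|W|$ pairs $(\sigma,\lambda)$. From each class, choose a pair with the largest $\dim\sigma^S$. Then
$R$ maps onto the direct sum, over the chosen pairs, of $\dim\sigma^S$ copies of $I(\sigma,\lambda)^\vee$. The
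multiplicity of $\delta$ in this sum is at least
$$
\frac1{|W|}\sum_\sigma|W|\,\dim\sigma^S\,[\delta^*:\sigma]=\dim\delta^S.
$$
By part (1), the maps $T_{\sigma,\eta,\lambda}$ with $c_\sigma(\lambda)=c$ are jointly injective on the fibre of
$R_\delta$ at $c$.

(3) Let $c_0$ be the point defined by $\gt m$, and let $\mathcal O$ be the ring of holomorphic germs at $c_0$.
For $\lambda_0\in c_\sigma^{-1}(c_0)$, the ring $\mathcal O_{\lambda_0}$ of holomorphic germs at $\lambda_0$ is a
finite $\mathcal O$-module via $c_\sigma$. Realise all $I(\sigma,\lambda)^\vee$ on one $\bK$-module $I_\sigma$ and
clear the poles. Our families define a map of finite $\mathcal O$-modules
$$
\Phi\colon\ \mathcal O\otimes_ZR_\delta\longrightarrow
Q:=\bigoplus_{\sigma,\eta,\lambda_0}\mathcal O_{\lambda_0}\otimes(I_\sigma)_\delta .
$$
By part (2), its kernel has rank zero. By part (1) and flatness of $\mathcal O$ over $Z$, its source is
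torsion-free. So $\Phi$ is injective. The Artin--Rees lemma gives an $m$ such that
$R_\delta\cap\Phi^{-1}(\gt m^mQ)\subset\gt m^jR_\delta$.

Put $E=\bigoplus_{\sigma,\eta,\lambda_0}(\mathcal O_{\lambda_0}/\gt m^m\mathcal O_{\lambda_0})\otimes I_\sigma$.
This module and its contragredient are induced from finite-dimensional representations of $P$, and their
globalisations are the smoothly induced representations. The functional attached to the morphism $R\to E$ is
given by finitely many Taylor coefficients of holomorphic families of distributions. Hence it is continuous.
\end{proof}

\begin{thm}\label{cont}
Let $(G,G')$ belong to one of the seven families. Then the map $(\ast)$ is bijective for all Harish-Chandra modules
$\pi$ of $G$ and $\pi'$ of $G'$.
\end{thm}
\begin{proof}
(1) In cases (1)--(5), we show that every morphism $T\colon R\to E$ to a Harish-Chandra module is continuous.
Decomposing $E$ under $Z$, we may assume that $\gt m^jE=0$. Choose a finite set $\Delta$ of $\bK$-types such that
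each non-zero submodule of $E$ contains one of them. Let $T_0\colon R\to E_0$ be the direct sum of the morphisms
given by Lemma~\ref{ar} for $\delta\in\Delta$. The submodule $T(\ker T_0)$ contains no type from $\Delta$, so it is
zero.

The continuous functional attached to $T_0$ vanishes on the annihilator of $T_0(R)$ in $E_0^\vee$, and hence on its
closure. By exactness of globalisation, the morphism $R\to T_0(R)$ is continuous. Now $T$ is its composite with a
morphism of Harish-Chandra modules. By functoriality of globalisation, $T$ is continuous. Thus every
$(\gt h,L)$-invariant functional on a Harish-Chandra module of $\bG$ extends continuously.

(2) The same is true in $(4')$ and $(5')$. Let $\Pi$ be a Harish-Chandra module for the product of the special
orthogonal groups, and let $L_1\subset L$ be the corresponding subgroup. Induce $\Pi$ to the product of the full
orthogonal groups. As an $(\gt h,L)$-module, the result contains ${\rm Ind}_{L_1}^L\Pi$ as a direct summand. So an
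$(\gt h,L_1)$-invariant functional on $\Pi$ is the restriction of an $(\gt h,L)$-invariant one, and part (1) applies.

(3) A $(\gt g',K')$-map $\varphi\colon\pi\to\pi'$ gives an invariant functional on $\pi\otimes\pi'^\vee$. Its
continuous extension is a $G'$-map from $\pi^\infty$ to the continuous dual of $(\pi'^\vee)^\infty$. By the
Dixmier--Malliavin theorem, $\pi^\infty$ is spanned by $C_c^\infty(G')\pi^\infty$. Hence the image lies in
$\pi'^{\,\infty}$. By the closed graph theorem, we obtain a continuous operator
$\pi^\infty\to\pi'^{\,\infty}$, and it extends $\varphi$.
\end{proof}

\end{document}
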